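\documentclass[envcountsame]{llncs}
\usepackage{amsmath, amsfonts, amssymb}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\eos}{\text{\$}}

\title{Streaming Pattern Matching\\ in a Constant Number of Words}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
We determine the space needed for randomised exact pattern matching in one or many streams, when each output must be correct with constant probability. For a pattern of length $m$ and one stream, the known bounds were $\Omega(\log m)$ and $O(\log^2 m)$ bits. We give an algorithm that uses $O(\log m)$ bits in total, including its random bits and all that it remembers about the pattern. It reads the pattern once, takes polylogarithmic worst case time per text symbol and never misses a match. With $O(\log m\log(1/\delta))$ bits, the probability of a false match at any given position is at most $\delta$. For $s$ streams we show that $\Theta(s\log m)$ bits are necessary and sufficient, and that the $k$-mismatch and $k$-difference problems need $\Omega(ks\log(m/k))$ bits. This settles, for exact matching, a question of Clifford, Jalsenius, Porat and Sach, and shows that their randomised lower bounds for the other two problems cannot in general be met.
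\end{abstract}

\section{Introduction}

A pattern $P$ of length $m$ is fixed, and symbols then arrive one by one, each extending one of $s$ texts. After every arrival we must say whether the text that has just grown ends with $P$. We ask how much memory this takes when each answer has to be correct with constant probability and everything is counted, including whatever is remembered about $P$.

For a single text, Porat and Porat~\cite{PP09} showed in 2009 that $O(\log m)$ words, that is $O(\log^2 m)$ bits, are enough. The best lower bound is the $\Omega(\log m)$ bits needed to test two strings for equality. Clifford, Jalsenius, Porat and Sach recorded this quadratic gap in~\cite{CJPS11}. They returned to it when they introduced the multiple stream model~\cite{CJPS12}. There they observed randomised lower bounds of $\Omega(\log m+s)$ bits for exact matching and $\Omega(\log m+ks)$ bits for $k$-mismatch and $k$-difference, and asked whether any algorithm attains them. We know of no published algorithm that uses $o(\log^2 m)$ bits in this setting, even for $s=1$.

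We close the gap by showing that a constant number of words suffices. Up to a constant factor, searching a stream for a pattern takes no more space than comparing the pattern with one string. The algorithm is uniform, and it needs neither a random oracle nor any unproved assumption.

In Section~\ref{sec:clock} we describe the main device, a single counter that keeps time for all scales of the pattern at once. In Section~\ref{sec:bits} we show that the rules which drive it can be stored in $O(\log m)$ bits. Section~\ref{sec:exact} proves the main result, which is that $O(\log m\log(1/\delta))$ bits per stream give error probability $\delta$ per output. In Section~\ref{sec:space} we prove a matching $\Omega(s\log m)$ bit lower bound for constant $\delta$, together with its analogues for $k$-mismatch and $k$-difference. Section~\ref{sec:open} lists what remains open.

As in~\cite{CJPS11,CJPS12}, the error guarantee applies to each output separately. Our space bound is $o(\log^2 m)$ whenever $\delta=m^{-o(1)}$. For polynomially small $\delta$ it is the same as that of Porat and Porat.

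\section{Related work}

The algorithm of~\cite{PP09} is built on the fingerprints of Karp and Rabin~\cite{KR87}. Erg\"un, Jowhari and Sa\u{g}lam~\cite{EJS10} removed its offline preprocessing, and Breslauer and Galil~\cite{BG14} made it run in real time. Both versions keep a logarithmic number of fingerprints. A constant number of words has long been known to suffice when the pattern and the text can be read again for free~\cite{GS83}, and free access to just one of the strings is studied in~\cite{MRRS21,CEEGS26}. In our setting no symbol of either string can be read twice.

For multiple streams, the deterministic algorithms of~\cite{CJPS12} use $O(m+s)$ words for exact matching and $O(m+ks)$ words for $k$-mismatch and $k$-difference. Golan, Kopelowitz and Porat~\cite{GKP18} gave randomised algorithms for dictionary matching with polylogarithmically many words per stream. In a single stream, $k$-mismatch can be solved in $O(k\log m\log(m/k))$ bits~\cite{CKP19}, and $k$-difference in space polynomial in $k$ and $\log m$~\cite{KPS21,BK23}. Constant error per output is also the model in which Ganardi, Hucke and Lohrey~\cite{GHL18} classified the space needed to test a sliding window against a fixed regular language.

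Several of our ingredients have been used before. Cutting a string into blocks by local rules, naming the blocks and repeating is the method of locally consistent parsing~\cite{SV94,MSU97,Jez15}, which was applied to streams in~\cite{BK23}. There a name takes at least a word, so a stream needs at least a word for each level. Our hash functions are those of Alon, Goldreich, H\aa{}stad and Peralta~\cite{AGHP92}, and the table in Section~\ref{sec:bits} comes from Newman's argument for saving random bits~\cite{Newman91}.

\subsection{Preliminaries and an outline of the method}

Symbols are integers bounded by a polynomial in $m$, the length $m\geq2$ is known in advance, and $0<\delta\leq1/2$. The pattern and the texts are fixed before the algorithm makes its random choices. Logarithms are to base two, and $[u]=\{0,\dots,u-1\}$.

We use the \emph{read-only preprocessing model} of~\cite{CJPS12}. Preprocessing produces a \emph{pattern space}, which is never changed afterwards and can be shared by all streams. Everything else that a stream needs is its \emph{text space}. We measure both in bits, and stored random bits are part of the pattern space.

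For a function $g:[u]\to\{0,1\}^{\lambda}$ and a set $S\subseteq[u]$, we write $g(S)$ for the bitwise exclusive or of the values $g(x)$ over $x\in S$. This can be accumulated in $\lambda$ bits while the elements of $S$ go by. We call the function in the next lemma a \emph{$\lambda$-bit set hash}.

\begin{lemma}[\cite{AGHP92}]\label{lem:hash}
There is a random function $g:[u]\to\{0,1\}^{\lambda}$ such that, for any two distinct sets $S,S'\subseteq[u]$, we have $\Pr[g(S)=g(S')]\leq2^{1-\lambda}$. It can be stored and evaluated in $O(\log u+\lambda)$ bits, and evaluation takes time polynomial in $\log u+\lambda$.
\end{lemma}
\begin{proof}
Take the least $n\geq\log u+\lambda$ of the form $2\cdot3^i$, so that the irreducible polynomial $z^n+z^{n/2}+1$ defines the field with $2^n$ elements. Choose $r$ and $y$ uniformly from this field, and let $g(x)$ be the first $\lambda$ bits of $yr^x$. The sum of $r^x$ over the symmetric difference of $S$ and $S'$ is a nonzero polynomial in $r$ of degree less than $u$. It vanishes with probability at most $u/2^n\leq2^{-\lambda}$. If it does not vanish, its product with $y$ is uniform.
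\qed
\end{proof}

The algorithm of Porat and Porat follows about $\log m$ groups of candidate matches, one for each scale. Allowing constant error does not obviously help it. A candidate of length $2^j$ has to be examined at exactly the right moment, and a timer for that purpose already takes $j$ bits.

We replace the timers by one counter, the \emph{clock}, which has a small digit for each level. When a certain piece of the pattern seems to have gone by at some level, that digit is reset and a carry is passed upwards. The clock then no longer shows the true time. However, its digits fall into step one after another inside every occurrence of $P$, so it can time all levels at once. Its lower digits also give each symbol an address relative to each enclosing block. Hashing the set of pairs (address, symbol) gives a fingerprint of the block with a constant number of bits.

Done directly, this would need a hash function with a long seed at every level. To avoid that cost we group the levels into $O(\log m/\log\log m)$ stages. Each stage sees its input only through names of $O(\log\log m)$ bits supplied by the stage below.

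\section{A clock driven by the text}\label{sec:clock}

We use the parameters
\[
K=\max\big\{8,\lfloor(\log m)^{1/7}\rfloor\big\},\quad
\lambda=\lceil\log(4/\delta)\rceil,\quad
\nu=\lambda+\big\lceil\log(2\log(m+1)+1)\big\rceil .
\]
Let $\eos$ be a new symbol. A \emph{closed string} is an ordinary string followed by $\eos$. The output for the text $T$ read so far will be defined in terms of the closed string $T\eos$.

We construct levels $0,\dots,t$ in turn. The number $t$ and the rules of each level are chosen by looking at $P\eos$. Once chosen, the rules apply to every closed string~$X$.

\paragraph{Ticks and blocks.}
Level $j$ cuts $X$ into \emph{$j$-blocks} at positions called \emph{$j$-ticks}. Both ends of $X$ are ticks at every level, and the $0$-blocks are the single symbols. Every $(j+1)$-block consists of at most $4b_j$ consecutive $j$-blocks, its \emph{children}, for an integer $b_j\geq2$ chosen below. The \emph{tree} of a $0$-block is its symbol, and the tree of any other block is the sequence of the trees of its children.

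Each $j$-tick is either \emph{valid} or invalid at level $j$. Informally, it is valid if a certain prefix of the pattern appears to end there. The right end of $X$ is never valid, and all other $0$-ticks are valid.

\paragraph{Stages and addresses.}
Some levels, including level $0$, are \emph{base levels}. Let $\beta(j)$ be the highest base level that is at most $j$, and let
\[
R_j=\prod_{\beta(j)\leq i<j}4b_i .
\]
We make $j+1$ a base level exactly when $4b_jR_j>K$. Thus $R_j\leq K$ for all $j$. The levels with a common value of $\beta(j)$ form a \emph{stage}.

The \emph{address} of a $\beta(j)$-block inside a $j$-block is the number in $[R_j]$ whose mixed radix digits are the child indices on the path down to it. Its address inside a $(j+1)$-block is defined in the same way and lies in $[4b_jR_j]$. Addresses increase from left to right.

\paragraph{Names, views and labels.}
For each base level $\beta$ we draw a $\nu$-bit set hash $g_\beta$ and a $\lambda$-bit set hash $f_\beta$, each with fresh random bits.
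\begin{itemize}
\item A block at a base level has a \emph{name}. The name of the $0$-block $c$ is $g_0(\{c\})$. If $j+1$ is a base level, the name of a $(j+1)$-block is $g_{j+1}(S)$, where $S$ is the set of pairs (address, name) of the $\beta(j)$-blocks inside it. Blocks with equal trees have equal names.
\item The \emph{letter} of a block at a base level is its name together with the validity, at that level, of its right end.
\item The \emph{view} of a $j$-block is the set of pairs (address, letter) of the $\beta(j)$-blocks inside it. At a base level this is a single pair. At any other level, a view is equivalent to the sequence of the views of the children.
\item The \emph{label} of a $j$-block with view $V$ is $f_{\beta(j)}(V)$ together with the validity, at level $j$, of its left end.
\end{itemize}

\paragraph{From one level to the next.}
Each level $j$ has an \emph{anchor} $\alpha_j$, which is a valid $j$-tick of $P\eos$. We start with $\alpha_0=0$. Let $B_1,\dots,B_{N_j}$ be the $j$-blocks of $P\eos$ after $\alpha_j$. Put $e_j=3$ if $j$ is a base level and $e_j=0$ otherwise. Let $\ell_j$ be the least index $\ell>e_j+1$ such that $B_\ell$ and $B_{e_j+1}$ have different views, and let $\ell_j=N_j$ if there is none. Let $L_j$ be the sequence of the labels of $B_1,\dots,B_{\ell_j}$, and let $\alpha_{j+1}$ be the right end of $B_{\ell_j}$.

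If $\ell_j=N_j$, we set $t=j$ and stop. Otherwise we set $b_j=\ell_j-e_j\geq2$ and choose a \emph{bit function}, which maps views to $\{0,1\}$, such that
\begin{equation}\label{eq:bit}
B_{e_j+1}\text{ has bit }0\qquad\text{and}\qquad B_{\ell_j}\text{ has bit }1 .
\end{equation}
Section~\ref{sec:bits} explains this choice, which uses no further randomness.

In any closed string, we now declare a $j$-tick to be a $(j+1)$-tick if at least one of the following holds:
\begin{enumerate}
\item the $b_j$ preceding $j$-blocks have the bits $0^{b_j-1}1$ (we call the tick a \emph{mark});
\item $4b_j$ $j$-blocks have passed since the previous $(j+1)$-tick (an \emph{overflow});
\item it is an end of the string.
\end{enumerate}
A $(j+1)$-tick other than the right end is valid if it is preceded by $\ell_j$ $j$-blocks whose labels spell $L_j$. In particular $\alpha_{j+1}$ is a valid mark of $P\eos$.

\paragraph{The output.}
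We report a match if and only if the labels of the last $\ell_t$ $t$-blocks of $T\eos$ spell $L_t$.

\medskip
We need three facts about this construction, all of which hold for every outcome of the random choices. Note first that two occurrences of $0^{b_j-1}1$ cannot overlap, so marks are at least $b_j$ $j$-blocks apart.

\begin{lemma}\label{lem:size}
We have $\prod_{j<t}4b_j\leq(m+1)^5$. Consequently $t\leq2\log(m+1)$, and there are at most $1+5\log(m+1)/\log K$ stages.
\end{lemma}
\begin{proof}
Let $j<t$. Counting the marks, the overflows and the right end after $\alpha_{j+1}$ gives
\[
N_{j+1}\leq\frac{N_j-\ell_j}{b_j}+\frac{N_j-\ell_j}{4b_j}+1\leq\frac{5N_j}{4b_j}\,.
\]
As $N_0=m+1$ and $N_t\geq1$, it follows that $\prod_{j<t}(4b_j/5)\leq m+1$. The first claim holds because $4b\leq(4b/5)^5$ for $b\geq2$. In the product of the $4b_j$, each level contributes a factor of at least $8$, and each stage but the last contributes more than $K$.
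\qed
\end{proof}

The second fact is that validity depends on only a few blocks. Put $c_j=4$ if $j$ is a base level and $c_j=5$ otherwise.

\begin{lemma}\label{lem:local}
Take two $j$-ticks, in the same or in different closed strings, neither of which is a right end. Suppose that each is preceded by $c_j$ $j$-blocks, and that these two sequences of blocks have the same trees, or that they have the same views. Then the two ticks have the same validity at level $j$.
\end{lemma}
\begin{proof}
The claim is immediate at level $0$, and for views at a base level. We prove the remaining cases by induction, passing from levels at most $j$ to level $j+1$.

Call a $(j+1)$-block short if it has fewer than $b_j$ children and does not contain $\eos$. A short block ends at a mark, so it starts neither at a mark nor at the left end of the string. The block before it therefore ended by overflow and has $4b_j$ children. Pairing each short block with its predecessor shows that $r$ consecutive $(j+1)$-blocks without $\eos$ have at least $(r-1)b_j+1$ children in total. We claim that
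\[
(c_{j+1}-1)b_j+1\geq\ell_j+c_j .
\]
If $j$ is not a base level, this follows from $3b_j+1\geq b_j+5$. If $j$ is a base level and $j+1$ is not, it reads $4b_j+1\geq b_j+7$. If both are base levels, then $4b_j>K\geq8$, so $b_j\geq3$ and $3b_j+1\geq b_j+7$.

Hence the last $\ell_j+c_j$ $j$-blocks before the two ticks have the same trees, or the same views. By induction, the left ends of the last $\ell_j$ of them have the same validity. These $\ell_j$ blocks also have the same views. This needs an argument only in the case of trees. There the names are equal, and every $\beta(j)$-tick that matters is preceded by at least four $\beta(j)$-blocks with equal trees, so the induction hypothesis applies to it. The last $\ell_j$ labels are therefore the same.
\qed
\end{proof}

\begin{lemma}\label{lem:runs}
Each sequence $L_j$ consists of at most nine runs of equal labels.
\end{lemma}
\begin{proof}
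The blocks $B_r$ with $e_j<r<\ell_j$ have a common view. By Lemma~\ref{lem:local}, those with $e_j+c_j<r<\ell_j$ have a common label. At most $e_j+c_j+1\leq8$ other blocks remain.
\qed
\end{proof}

\section{Choosing the bit functions}\label{sec:bits}

A bit function has to separate two views, as in~\eqref{eq:bit}. Ours will assign a bit to each pair (address, letter), take the parity of these bits over the view, and complement the result if necessary. Such a function can be accumulated in one bit of text space. The difficulty is to describe it in little pattern space.

One choice is to take a pair that lies in exactly one of the two views and to assign $1$ to that pair alone. This takes $O(\log K+\nu)$ bits to describe. We can afford it once in each stage, and we use it at level $j$ whenever $j+1$ is a base level.

Call the other levels $j<t$ \emph{inner}. These are the levels with $4b_jR_j\leq K$, and a stage has at most $\log_8K$ of them. The inner levels of all stages share one table
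\[
G:[K^3]\times[K]\times[K]\times[K^2]\to\{0,1\},
\]
which takes $K^7=O(\log m)$ bits.

Consider the stage with base level $\beta$, and the first $K$ letters of $P\eos$ after $\alpha_\beta$, or all of them if there are fewer. A universal hash family~\cite{CW79} from letters to $[K^2]$ has a member $h$ that is injective on these letters. We take the first such member, which is described by $O(\nu+\log K)$ bits. The stage also stores an index $x\in[K^3]$. Its inner level $j$ assigns to the pair $(a,\gamma)$ the bit
\[
G\big(x,\;j-\beta,\;a,\;h(\gamma)\big).
\]
We call $x$ \emph{good} if, when the stage is constructed in this way, the two views to be separated receive different parities at every inner level.

\begin{lemma}\label{lem:table}
There is a table $G$, depending only on $K$, for which every possible sequence of letters has a good index. Whether an index is good depends only on the images under $h$ of the first $K$ letters, and on whether these letters reach the end of the string.
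\end{lemma}
\begin{proof}
The $(j+1)$-ticks from the mark $\alpha_{j+1}$ onwards depend only on the $j$-blocks after $\alpha_j$. So the construction of the stage depends only on the letters after $\alpha_\beta$. Suppose that levels $\beta,\dots,j-1$ are inner. Apart from the first three, the number of $\beta$-blocks between $\alpha_\beta$ and $\alpha_j$ is at most
\[
\sum_{\beta\leq i<j}b_iR_i=\frac14\sum_{\beta\leq i<j}R_{i+1}\leq\frac{2K}{7}\,,
\]
since $R_{i+1}\geq8R_i$ and $R_j\leq K$. To decide whether level $j$ is inner, and if so to find its two views, it is enough to inspect the next $e_j+\lfloor K/(4R_j)\rfloor$ $j$-blocks. In all we use at most $3+2K/7+K/4\leq K$ letters. As $h$ is injective on them, it preserves equality and inequality of views. This proves the second claim, and leaves at most $K^{3K}$ inputs to consider.

Fix one such input and an index $x$, and fill $G$ with independent random bits. The two views at an inner level $j$ are determined by entries whose second argument is less than $j-\beta$. They therefore receive different parities with conditional probability $1/2$. So $x$ is good with probability at least $2^{-\log_8K}\geq1/K$, independently for different $x$. The probability that some input has no good index is at most $K^{3K}e^{-K^2}$, which is less than $1$ for $K\geq8$.
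\qed
\end{proof}

We find the first such table by exhaustive search, in $O(\log m)$ bits and time polynomial in $m$. Each stage uses its first good index. The following consequence will be important.

\begin{quote}
$(*)$ Once the letters at a base level $\beta$ are fixed, so are all ticks, anchors and views of its stage, and also the ticks, anchor and trees of the next base level. None of them depends on $f_\beta$.
\end{quote}

\section{Exact matching}\label{sec:exact}

We first prove that the output is correct, and then describe how to compute it. Fix the text $T$ read so far and let $X=T\eos$.

We say that level $j$ \emph{agrees} if $X$ has at least $N_j$ $j$-blocks and the last $N_j$ of them have the same trees as the last $N_j$ in $P\eos$. In that case the part of $P\eos$ after $\alpha_j$ is a suffix of $X$, and we identify corresponding positions of the two strings. Level $0$ agrees if and only if $T$ ends with $P$. The next lemma is the reason for skipping three blocks at each base level.

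\begin{lemma}\label{lem:agree}
If a base level agrees, then all higher levels agree.
\end{lemma}
\begin{proof}
Let $\beta$ be a base level that agrees. We show for each level $j$ of its stage that $j$ agrees and that the $j$-blocks after $\alpha_j$, except perhaps the first $e_j$, have the same views in both strings. For $j=\beta$ the names are equal because the trees are. From the fourth block onwards, the right ends have the same validity by Lemma~\ref{lem:local}, or because they end the string.

Suppose the claim holds for some $j<t$. Then the blocks in question have the same bits in both strings, so $\alpha_{j+1}$ is a mark in both. Every later decision about a $(j+1)$-tick depends only on these bits and on the previous $(j+1)$-tick. So level $j+1$ agrees. If it is not a base level, the views are also equal. If it is one, we repeat the argument for its stage.
\qed
\end{proof}

\begin{lemma}\label{lem:complete}
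If $T$ ends with $P$, then a match is reported.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:agree} all levels agree. We show by induction that the $j$-ticks from $\alpha_j$ onwards have the same validity in both strings. This is clear for $j=0$. If it holds at all levels up to $j$, then the $j$-blocks after $\alpha_j$ have the same views and the same labels. Every $(j+1)$-tick from $\alpha_{j+1}$ onwards is preceded by at least $\ell_j$ of these blocks, which gives the claim for $j+1$. At level $t$ we conclude that the last $\ell_t$ labels of $X$ spell $L_t$.
\qed
\end{proof}

Names are short, and many of them may collide. Only one pair at each base level matters. Number the $j$-blocks of $X$ and of $P\eos$ from the right. The \emph{first difference} at level $j$ is the first pair of equally numbered blocks with different trees, if there is such a pair.

\begin{lemma}\label{lem:names}
With probability at least $1-\delta/2$, at every base level that has a first difference, its two blocks have different names.
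\end{lemma}
\begin{proof}
At level $0$ the claim fails with probability at most $2^{1-\nu}$. Suppose it holds at the base level $\beta$, and let $B$ and $B'$ be the first difference at the next base level $\beta'$. We claim that the two sets of pairs (address, name) from which their names are computed are different.

This is clear if the $\beta$-blocks inside $B$ and $B'$ occupy different sets of addresses. Otherwise the two trees have the same shape down to level $\beta$, so the $\beta$-blocks at some address have different trees. All blocks to the right of $B$ and $B'$ have equal trees. Hence the rightmost such pair of $\beta$-blocks is the first difference at level $\beta$, and its names differ.

The two sets are determined before $g_{\beta'}$ is drawn, so they collide with probability at most $2^{1-\nu}$. There are at most $2\log(m+1)+1$ base levels, so the total probability of failure is at most $2^{1-\lambda}\leq\delta/2$.
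\qed
\end{proof}

Labels have too few bits for a union bound over the stages. Instead we show that a false match requires one particular collision, which is singled out before the hash function responsible for it is drawn.

\begin{lemma}\label{lem:sound}
If $T$ does not end with $P$, then a match is reported with probability at most $\delta$.
\end{lemma}
\begin{proof}
Level $0$ does not agree. By Lemma~\ref{lem:agree} there is exactly one stage with the following property: its base level $\beta$ does not agree, and either it is the last stage or the next base level agrees. Call this stage \emph{critical}. Let $\beta'$ be the next base level, or $t+1$ if there is none.

Reveal the hash functions in the order of the construction. By $(*)$, we know whether the stage with base level $\beta$ is critical before $f_\beta$ is drawn. Suppose that it is. Let $\tau_{\beta'}$ be the position of $\alpha_{\beta'}$ in $X$, which is the right end if $\beta'=t+1$. For $j=\beta'-1,\dots,\beta$, let $\tau_j$ be the tick of $X$ that lies $\ell_j$ $j$-blocks before $\tau_{j+1}$. If all these ticks exist, pair the $j$-blocks between $\tau_j$ and $\tau_{j+1}$ in $X$ with those between $\alpha_j$ and $\alpha_{j+1}$ in $P\eos$. If some pair has different views, call the first such pair the \emph{witness}. By $(*)$ again, the witness is fixed before $f_\beta$ is drawn. Its two views collide under $f_\beta$ with conditional probability at most $2^{1-\lambda}\leq\delta/2$. Exactly one stage is critical, so the overall probability that a witness exists and collides is at most $\delta/2$.

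Now suppose that a match is reported and that the event of Lemma~\ref{lem:names} holds. We show that a witness exists and collides. The last $\ell_t$ labels at level $t$ spell $L_t$. The first label of each $L_j$ records a valid left end, because $\alpha_j$ is valid. So these $\ell_t$ blocks start at a valid tick, which is preceded by $(t-1)$-blocks spelling $L_{t-1}$, and so on down to level $0$. All levels from $\beta'$ to $t$ agree, so this chain of ticks passes through $\tau_{\beta'}$. Hence $\tau_{\beta'-1},\dots,\tau_\beta$ exist and paired blocks have equal labels. In particular a witness, if there is one, collides.

Suppose that there is no witness. Then the $\beta$-blocks between $\tau_\beta$ and $\tau_{\beta'}$ have the same sequence of names as those between $\alpha_\beta$ and $\alpha_{\beta'}$. After $\tau_{\beta'}$ even the trees are the same. So the last $N_\beta$ $\beta$-blocks of the two strings have equal names. But level $\beta$ does not agree, so its first difference is among these blocks. This contradicts the event of Lemma~\ref{lem:names}.
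\qed
\end{proof}

We now turn to the implementation.

\paragraph{Pattern space.}
For each level we store $\ell_j$, one bit saying whether the parity is complemented, and the run-length encoding of $L_j$. By Lemma~\ref{lem:runs} this takes $O(\log\ell_j+\lambda)$ bits. For each stage we store $f_\beta$, $h$, $x$ and the pair used by its last level, in $O(\nu+\log K)$ bits. The function $g_{j+1}$ of a base level $j+1$ takes $O(\log b_j+\log K+\nu)$ bits. Finally, $g_0$ and $G$ take $O(\log m+\nu)$ bits.

\paragraph{Text space.}
For each level $j$ we keep the last nine runs of its sequence of labels, with lengths capped at $\ell_j$. These tell us whether the sequence ends with $L_j$. We keep the validity of the last $j$-tick and the partial value of $f_{\beta(j)}$ for the unfinished $j$-block. If $j<t$, we also keep the partial parity of that block, the number of trailing $0$ bits capped at $b_j$, and the digit of the clock, which is the number of $j$-blocks finished since the last $(j+1)$-tick. This is $O(\log\ell_j+\lambda)$ bits. At each base level we keep a further $\nu$ bits for the partial name of the unfinished block. Trees and views are never stored.

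\paragraph{Processing a symbol.}
An arriving symbol is a finished $0$-block. Whenever a block at a base level is finished, we know its letter. The digits give its address inside the unfinished block at each level of its stage and at the next base level, so we can add its contribution to all the partial values. Whenever a $j$-block is finished, we know its label and its bit. We update the data for level $j$, and decide whether this is a $(j+1)$-tick and whether it is valid. If it is a tick, a $(j+1)$-block has been finished and we continue upwards. To produce the output we copy the text space, feed $\eos$ to the copy and inspect level $t$. In all we evaluate $O(t+1)$ hash functions per symbol.

\paragraph{Reading the pattern.}
We feed $P\eos$ through the stages that have already been constructed, in the same way as a text. The next stage needs only the letters after its anchor $\alpha_\beta$. It buffers $K$ of them, or all that remain, and uses them to find $h$, $x$ and its inner levels by Lemma~\ref{lem:table}. It then replays the buffer and carries on with the arriving letters. At its last level it holds the views of $B_{e_j+1}$ and of the current block explicitly, until they differ or the string ends. A replay passes fewer than $K$ letters to the following stage, so at most two buffers exist at any time. The buffers and views take $O(K\nu)$ bits, and the total time is polynomial in $m/\delta$.

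\medskip
The next lemma collects the bounds.

\begin{lemma}\label{lem:main}
Exact matching can be solved in the read-only preprocessing model with $O(\log m\log(1/\delta))$ bits of pattern space and text space, and with worst case time per symbol polynomial in $\log(m/\delta)$. Every match is reported, and any other given position is reported with probability at most $\delta$. Preprocessing makes one pass over the pattern within the same space.
\end{lemma}
\begin{proof}
Correctness is given by Lemmas~\ref{lem:complete} and~\ref{lem:sound}. We have $\ell_j\leq b_j+3$ for $j<t$, and $\ell_t\leq m+1$. By Lemma~\ref{lem:size}, the costs of the levels therefore sum to $O(\lambda\log m)$. Since $\nu=\lambda+O(\log K)$ and there are $O(\log m/\log K)$ stages, the costs of the stages also sum to $O(\lambda\log m)$. The same bound covers $g_0$, $G$, the buffers and the working space for evaluating hash functions. The time bound follows from Lemmas~\ref{lem:hash} and~\ref{lem:size}.
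\qed
\end{proof}

None of these bounds depends on the length of the text. Giving each stream its own text space yields our main theorem.

\begin{theorem}\label{thm:main}
Exact matching in $s$ streams can be solved in $O(s\log m\log(1/\delta))$ bits of space, with no missed matches and with error probability at most $\delta$ per output. The worst case time per symbol is polynomial in $\log(m/\delta)$. In particular, for one stream and constant $\delta$, a constant number of $\Theta(\log m)$-bit words suffices.
\end{theorem}

\section{Space lower bounds}\label{sec:space}

We now show that Theorem~\ref{thm:main} is optimal for constant $\delta$ and every $s$. The same reduction covers $k$-mismatch and $k$-difference, where it is enough to decide whether the Hamming distance to the last $m$ symbols, or the least edit distance to a suffix of the text, is at most $k$. Exact matching is the case $k=0$.

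In the \textsc{Augmented Indexing} problem Alice has $n$ bits. Bob has an index and all of her bits before that index, and he must find the bit at the index after one message from Alice. With error probability at most $1/3$, the message needs $\Omega(n)$ bits~\cite{MNSW98,BJKK04}. Our reduction refines the one in~\cite{CJPS12} by the usual encoding of this problem as a comparison of two numbers.

\begin{theorem}\label{thm:lower}
Let $0\leq k\leq m/2-1$. With error probability at most $1/3$ per output, the $k$-mismatch and $k$-difference problems in $s$ binary streams both require $\Omega\big(s(k+1)\log\frac{m}{k+1}\big)$ bits of space.
\end{theorem}
\begin{proof}
Let $P=0^m$. The Hamming distance is the number of 1s among the last $m$ symbols, and so is the least edit distance to a suffix. Indeed, a longer suffix needs an edit for each of its 1s, and a shorter suffix with $z$ zeros needs at least $m-z$ edits.

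Let $d=\lfloor\log\frac{m}{k+1}\rfloor\geq1$ and $D=2^d$. Alice reads her $s(k+1)d$ bits as numbers $x_{r,i}\in[D]$, for $r\in[s]$ and $i\in[k+1]$, each with its most significant bit first. She feeds $m$ symbols to stream $r$, with 1s exactly at the positions $iD+x_{r,i}$, counted from zero. She then sends the state of the algorithm to Bob.

Suppose that Bob wants a bit of $x_{r,i}$. Let $\theta$ be the number that has the same higher bits, which he knows, followed by a 1 and then by 0s. The wanted bit is 1 if and only if $x_{r,i}\geq\theta$. Bob feeds $iD+\theta$ symbols to stream $r$, exactly $i$ of which are 1s. The last $m$ symbols now contain his $i$ 1s, the last $k-i$ of Alice's, and one more if and only if $x_{r,i}\geq\theta$. So the distance exceeds $k$ exactly when the wanted bit is 1.
\qed
\end{proof}

\begin{theorem}\label{thm:tight}
For every $s\geq1$ and every constant error probability $0<\delta\leq1/3$ per output, the space complexity of exact matching in $s$ streams is $\Theta(s\log m)$ bits.
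\end{theorem}
\begin{proof}
Combine Theorem~\ref{thm:main} with Theorem~\ref{thm:lower} for $k=0$.
\qed
\end{proof}

The bound $\Omega(\log m+s)$ of~\cite{CJPS12} is therefore attained when $s$ is bounded, and only then. The bound $\Omega(\log m+ks)$ cannot be attained when $ks$ is unbounded and $k=o(m)$. For $k\leq m^{1-\varepsilon}$ with constant $\varepsilon>0$, Theorem~\ref{thm:lower} also shows that the $O(k)$ words per stream used by the deterministic algorithms of~\cite{CJPS12} are optimal, even among randomised algorithms.

\section{Open problems}\label{sec:open}

Our algorithm takes polylogarithmic time per symbol, while that of Breslauer and Galil takes constant time with $O(\log m)$ words. We do not know whether constant time and a constant number of words can be had together. It would also be interesting to know whether $O(\log m)$ bits are enough to make all outputs correct simultaneously, with constant probability, on a text of length $O(m)$.

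For $k$-mismatch and $k$-difference we have raised the lower bounds but have given no new algorithm. One mismatch can create or destroy a mark, after which the clock may run differently for a long time. With constant error per output, we do not know whether even the $1$-mismatch problem can be solved in $O(\log m)$ bits.

\begin{thebibliography}{99}

\bibitem{AGHP92}
N.~Alon, O.~Goldreich, J.~H\aa{}stad, and R.~Peralta.
\newblock Simple constructions of almost $k$-wise independent random variables.
\newblock {\em Random Structures and Algorithms}, 3(3):289--304, 1992.

\bibitem{BJKK04}
Z.~Bar-Yossef, T.~S. Jayram, R.~Krauthgamer, and R.~Kumar.
\newblock The sketching complexity of pattern matching.
\newblock In {\em RANDOM '04}, pages 261--272, 2004.

\bibitem{BK23}
S.~Bhattacharya and M.~Kouck\'y.
\newblock Streaming $k$-edit approximate pattern matching via string decomposition.
\newblock In {\em ICALP '23}, 2023. arXiv:2305.00615.

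\bibitem{BG14}
D.~Breslauer and Z.~Galil.
\newblock Real-time streaming string-matching.
\newblock {\em ACM Transactions on Algorithms}, 10(4), Article 22, 2014.

\bibitem{CW79}
J.~L. Carter and M.~N. Wegman.
\newblock Universal classes of hash functions.
\newblock {\em Journal of Computer and System Sciences}, 18(2):143--154, 1979.

\bibitem{CEEGS26}
P.~Charalampopoulos, T.~El~Ghazi, J.~Ellert, P.~Gawrychowski, and T.~Starikovskaya.
\newblock Suffix random access via function inversion: A key for asymmetric streaming string algorithms.
\newblock In {\em ICALP '26}, 2026.

\bibitem{CJPS11}
R.~Clifford, M.~Jalsenius, E.~Porat, and B.~Sach.
\newblock Space lower bounds for online pattern matching.
\newblock In {\em CPM '11}, pages 184--196, 2011. arXiv:1106.4412.

\bibitem{CJPS12}
R.~Clifford, M.~Jalsenius, E.~Porat, and B.~Sach.
\newblock Pattern matching in multiple streams.
\newblock In {\em CPM '12}, 2012. arXiv:1202.3470.

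\bibitem{CKP19}
R.~Clifford, T.~Kociumaka, and E.~Porat.
\newblock The streaming $k$-mismatch problem.
\newblock In {\em SODA '19}, 2019. arXiv:1708.05223.

\bibitem{EJS10}
F.~Erg\"un, H.~Jowhari, and M.~Sa\u{g}lam.
\newblock Periodicity in streams.
\newblock In {\em RANDOM '10}, pages 545--559, 2010.

\bibitem{GS83}
Z.~Galil and J.~Seiferas.
\newblock Time-space-optimal string matching.
\newblock {\em Journal of Computer and System Sciences}, 26(3):280--294, 1983.

\bibitem{GHL18}
M.~Ganardi, D.~Hucke, and M.~Lohrey.
\newblock Randomized sliding window algorithms for regular languages.
\newblock In {\em ICALP '18}, 2018.

\bibitem{GKP18}
S.~Golan, T.~Kopelowitz, and E.~Porat.
\newblock Towards optimal approximate streaming pattern matching by matching multiple patterns in multiple streams.
\newblock In {\em ICALP '18}, 2018.

\bibitem{Jez15}
A.~Je\.z.
\newblock Faster fully compressed pattern matching by recompression.
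\newblock {\em ACM Transactions on Algorithms}, 11(3), 2015.

\bibitem{KR87}
R.~M. Karp and M.~O. Rabin.
\newblock Efficient randomized pattern-matching algorithms.
\newblock {\em IBM Journal of Research and Development}, 31(2):249--260, 1987.

\bibitem{KPS21}
T.~Kociumaka, E.~Porat, and T.~Starikovskaya.
\newblock Small-space and streaming pattern matching with $k$ edits.
\newblock In {\em FOCS '21}, 2021. arXiv:2106.06037.

\bibitem{MRRS21}
T.~Mai, A.~Rao, R.~A. Rossi, and S.~Seddighin.
\newblock Optimal space and time for streaming pattern matching.
\newblock arXiv:2107.04660, 2021.

\bibitem{MSU97}
K.~Mehlhorn, R.~Sundar, and C.~Uhrig.
\newblock Maintaining dynamic sequences under equality tests in polylogarithmic time.
\newblock {\em Algorithmica}, 17(2):183--198, 1997.

\bibitem{MNSW98}
P.~B. Miltersen, N.~Nisan, S.~Safra, and A.~Wigderson.
\newblock On data structures and asymmetric communication complexity.
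\newblock {\em Journal of Computer and System Sciences}, 57(1):37--49, 1998.

\bibitem{Newman91}
I.~Newman.
\newblock Private vs.\ common random bits in communication complexity.
\newblock {\em Information Processing Letters}, 39(2):67--71, 1991.

\bibitem{PP09}
B.~Porat and E.~Porat.
\newblock Exact and approximate pattern matching in the streaming model.
\newblock In {\em FOCS '09}, pages 315--323, 2009.

\bibitem{SV94}
S.~C. \d{S}ahinalp and U.~Vishkin.
\newblock Symmetry breaking for suffix tree construction.
\newblock In {\em STOC '94}, pages 300--309, 1994.

\end{thebibliography}

\end{document}
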